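\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\Iw}{\mathrm{Iw}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}
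\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\covol}{covol}

\title{Torsion growth and mod $p$ homology growth\\ for unitary and symplectic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be an irreducible congruence lattice, uniform or not, in a product of groups $\SU(a,b)$ or in a power of $\Sp_{2g}(\R)$. We prove that the torsion in the homology of its principal congruence subgroups grows subexponentially in every degree, when the level runs through the factorials or through a set of integers of density one. Along the same levels, the normalized mod $p$ Betti numbers converge to the $L^2$-Betti numbers, uniformly in $p$. This confirms, for these groups and levels, the prediction of Bergeron and Venkatesh that torsion growth is governed by $L^2$-torsion. It applies to trivial coefficients and to all arithmetic modules.
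\end{abstract}

\section{Introduction and statement of the main results}

Let $\Gamma$ be an arithmetic lattice with symmetric space $X$, and let $(\Gamma_n)$ be a decreasing chain of normal subgroups of finite index with trivial intersection. By L\"uck's approximation theorem \cite{Lu94}, the rational Betti numbers of $\Gamma_n$, divided by $[\Gamma:\Gamma_n]$, converge to the $L^2$-Betti numbers of $\Gamma$. Bergeron and Venkatesh \cite[Conjecture 1.3]{BV} proposed that $L^2$-torsion plays the same role for torsion. For a uniform congruence lattice, a chain of congruence subgroups and an arithmetic module $M$, they conjectured that
\begin{equation}\label{BVLIM}
\lim_{n\to\infty}\frac{\log|\tors H_i(\Gamma_n;M)|}{[\Gamma:\Gamma_n]}
\end{equation}
exists for each $i$. It should vanish unless $X$ has fundamental rank one and $2i+1=\dim X$, in which case it should be given by the $L^2$-torsion. The same is expected of non-uniform lattices.

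The Cheeger--M\"uller theorem gives access to the alternating sum over $i$ of the quantities \eqref{BVLIM} when $M$ is strongly acyclic \cite{BV,ABB}. Wa\ss ermann's $L^2$-Cheeger--M\"uller theorem for manifolds-with-boundary \cite{Wa1} was used in \cite{Wa2} to identify the predicted analytic limit with a topological invariant for non-uniform hyperbolic lattices. An alternating sum does not bound its terms from above, however. For a closed oriented manifold of even dimension and trivial coefficients, it vanishes by Poincar\'e duality.

The known vanishing results for individual terms concern low degrees. In degree one and higher rank, there are the theorems of Ab\'ert, Gelander and Nikolov \cite{AGN} and of Slutsky \cite{Sl} on torsion, and of Fr\k{a}czyk, Mellick and Wilkens \cite{FMW} on mod $p$ homology. Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG} treat both in degrees below the $\Q$-rank. The extension to degrees below the real rank is posed as a conjecture in \cite{LLMSU}. For $\Sp_{2g}(\Z)$, whose virtual cohomological dimension is $g^2$, these results reach degree $g-1$. They do not apply to uniform lattices in $\SU(d,1)$.

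No argument valid for all aspherical manifolds can close this gap. Avramidi, Okun and Schreve found closed non-positively curved manifolds with linear mod $p$ homology growth outside the middle degree \cite{AOS1}, and even-dimensional ones with exponential torsion growth \cite{AOS2}.

In this paper we treat all degrees at once for two families of groups. Let $G$ be a simply connected, almost $\Q$-simple algebraic group over $\Q$ such that $G(\R)$ is non-compact and
\begin{equation}\label{TYPES}
G(\R)\cong \SU(a_1,b_1)\times\dots\times\SU(a_f,b_f)\qquad\text{or}\qquad G(\R)\cong\Sp_{2g}(\R)^f .
\end{equation}
Compact factors are allowed in the first case. Up to commensurability, this covers every arithmetic complex hyperbolic lattice, every irreducible lattice in $\SL_2(\R)^f$ with $f\ge2$, and the Siegel modular groups. The space $X$ is Hermitian, and we write $d$ for its complex dimension. Its $L^2$-torsion is zero, and its only non-zero $L^2$-Betti number lies in degree $d$, see \cite{Ol}. We denote by $\Gamma(N)\subseteq G(\Q)$ the principal congruence subgroup of level $N$, see Section \ref{GROUPS}.

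\begin{theorem}[Corollary \ref{MAINCOR}]\label{INTRO1}
There is a set $\mathcal N\subseteq\mathbb N$ of density one, containing $n!$ for every $n$, with the following property. Let $\Gamma\subseteq\Gamma(1)$ be a congruence subgroup, let $M$ be an arithmetic $\Gamma$-module, for instance $M=\Z$, and put $\Gamma_N=\Gamma\cap\Gamma(N)$. Then, for every $i\geq0$,
\begin{align}
\lim_{\mathcal N\ni N\to\infty}\frac{\log|\tors H_i(\Gamma_N;M)|}{[\Gamma:\Gamma_N]}&=0,\label{LIM1}\\
\lim_{\mathcal N\ni N\to\infty}\frac{\dim_K H_i(\Gamma_N;M\otimes K)}{[\Gamma:\Gamma_N]}&=\rk(M)\, b_i^{(2)}(\Gamma),\label{LIM2}
\end{align}
where the second limit is uniform over all fields $K$.
\end{theorem}

This follows from a quantitative bound, Theorem \ref{GROWTH}, which decays exponentially in the number of suitably split primes dividing the level exactly once. We do not obtain the conjecture for arbitrary chains. In particular, chains of prime power level are not covered.

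The proof rests on an exact vanishing theorem. Let $\ell\neq q$ be split primes in the sense of Definition \ref{SPLIT}, and let $k$ be a finite field of characteristic different from both. For a character $\chi$ of the split torus of $G(\F_\ell)$ with values in $k^\times$, let $I(\chi)$ be the associated principal series representation.

\begin{theorem}[Theorem \ref{VANISH}]\label{INTRO2}
Suppose that $\chi$ has trivial stabilizer in the Weyl group, and let $C$ be a cuspidal $k[G(\F_q)]$-module. Then, for every $N\geq3$ prime to $\ell q$,
\[ H^i(\Gamma(N);I(\chi)\otimes C)=0\qquad\text{for all } i\neq d. \]
\end{theorem}

Modules of this kind account for a fixed positive proportion of the regular representation of $G(\F_\ell)\times G(\F_q)$. If the level contains many pairs $(\ell,q)$, then all but a small part of the regular representation of $\Gamma/\Gamma_N$ involves such a module at two different pairs. One of the two pairs is prime to any given characteristic, so the integral cohomology of the large part is torsion-free and concentrated in degree $d$. The torsion coming from the small part is bounded in terms of its rank alone.

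Theorem \ref{INTRO2} belongs to a line of results stating that the generic part of the torsion cohomology of a Shimura variety lies in the middle degree. These are due to Lan--Suh \cite{LSuh}, Boyer \cite{Bo}, Caraiani--Scholze \cite{CS}, Koshikawa \cite{Kos} and Hamann--Lee \cite{HL}, among others. From the last four we take the strategy of discarding the non-ordinary locus and applying Artin vanishing. We need a statement with no restriction on the characteristic of $k$ other than the one above, and we prove it directly, using a torus action on local models. The use of Oort--Tate theory to study nearby cycles at this level follows Haines and Rapoport \cite{HR}. In characteristic zero, bounding cohomology growth through the local representations that can occur is a familiar method, see Marshall \cite{Ma}.

The paper is organized as follows. Section \ref{TORS} proves the bound on torsion in terms of rank. Section \ref{GROUPS} introduces the groups and the coefficient modules. In Section \ref{MAIN} we state the main results, and deduce the growth theorem from the vanishing theorem. Section \ref{LOCAL} contains the computation on local models. Section \ref{MODELS} collects the known results on integral models that we use, and Section \ref{PROOF} proves the vanishing theorem.

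\section{Torsion with coefficients in lattices of finite image}\label{TORS}

Throughout this section, $\Gamma$ is a group of type $\mathrm{FP}_\infty$. A \textbf{$\Gamma$-lattice} is a $\Z[\Gamma]$-module that is finitely generated and free over $\Z$. It has \textbf{finite image} if $\Gamma$ acts through a finite quotient. We fix an arbitrary $\Gamma$-lattice $M$ and a degree $i$, and put
\[ t(Q)\coloneqq\log|\tors H^i(\Gamma;M\otimes Q)| \]
for each $\Gamma$-lattice $Q$ of finite image.

\begin{lemma}\label{SUBADD}
If $0\to Q'\to Q\to Q''\to0$ is an exact sequence of $\Gamma$-lattices of finite image, then $t(Q)\leq t(Q')+t(Q'')$.
\end{lemma}

\begin{proof}
The sequence splits over $\Q$, so the connecting homomorphisms have finite image. The image $J$ of $H^i(\Gamma;M\otimes Q')$ in $H^i(\Gamma;M\otimes Q)$ is therefore a quotient of the former group by a finite subgroup. Hence $\log|\tors J|\leq t(Q')$. The quotient $H^i(\Gamma;M\otimes Q)/J$ embeds into $H^i(\Gamma;M\otimes Q'')$.
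\end{proof}

The next estimate is standard for permutation modules. We need it for lattices that have no distinguished basis.

\begin{proposition}\label{RANKBOUND}
There is a constant $c_0=c_0(\Gamma,M,i)$ such that, for every $\Gamma$-lattice $Q$ of finite image and every field $K$,
\[ t(Q)\leq c_0\rk Q\qquad\text{and}\qquad \dim_KH^i(\Gamma;M\otimes Q\otimes K)\leq c_0\rk Q. \]
\end{proposition}

\begin{proof}
Choose a basis of $M$ and a resolution of $\Z$ by finitely generated free $\Z[\Gamma]$-modules. Then $H^*(\Gamma;M\otimes Q)$ is computed by a complex whose differential into degree $i$ is a map $\delta\colon Q^a\to Q^b$, given by a matrix over $\Z[\Gamma]$ that does not depend on $Q$. The second inequality follows. Moreover, $\tors H^i(\Gamma;M\otimes Q)=\tors(Q^b/\delta Q^a)$.

For the first inequality, Lemma \ref{SUBADD} allows us to assume that $Q\otimes\Q$ is irreducible. Choose a $\Gamma$-invariant inner product on $Q\otimes\R$. For a subgroup $L\subseteq Q$, let $\covol(L)$ be its covolume in its real span, with $\covol(0)=1$. Scale the inner product so that the minimum of $\covol(L)^{1/\rk L}$ over all $L\neq0$ equals $1$. We use the inequality
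\[ \covol(L+L')\covol(L\cap L')\leq\covol(L)\covol(L') \]
from the theory of semistable lattices of Stuhler and Grayson \cite{Gr}. It shows that the subgroups of covolume $1$ are closed under sums. The largest of them is non-zero, saturated and $\Gamma$-invariant, and so it equals $Q$.

Thus $Q$ has covolume $1$, and all its subgroups have covolume at least $1$. The same holds for each orthogonal sum $Q^m$. Indeed, for $L\subseteq Q\oplus Q^{m-1}$ with projection $L'\subseteq Q^{m-1}$, one has $\covol(L)\geq\covol(L\cap Q)\covol(L')$, and we can argue by induction.

Since $\Gamma$ acts by isometries, $\|\delta\|\leq\nu$ for some $\nu\geq1$ independent of $Q$. Consequently,
\[ \covol(\delta Q^a)\leq\nu^{a\rk Q}\,\frac{\covol(Q^a)}{\covol(\ker\delta)}\leq\nu^{a\rk Q}. \]
The order of $\tors(Q^b/\delta Q^a)$ is the index of $\delta Q^a$ in its saturation. The saturation has covolume at least $1$, so this index is at most $\nu^{a\rk Q}$.
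\end{proof}

\section{Congruence subgroups and their coefficient modules}\label{GROUPS}

\subsection{The groups}

We fix a \textbf{PEL datum} $(D,*,V,\langle\,,\rangle,h)$ of type A or C in the sense of Kottwitz \cite[\S\S4--5]{Kot}. Thus $D$ is a simple $\Q$-algebra with center $F$ and positive involution $*$, and $V$ is a finitely generated $D$-module. The form $\langle\,,\rangle$ on $V$ is alternating and non-degenerate, with $\langle bx,y\rangle=\langle x,b^*y\rangle$, and $h$ is a compatible polarized complex structure on $V\otimes\R$. Let $\widetilde G$ be the group of $D$-linear similitudes of $V$ with multiplier in $\mathbb G_m$. It is connected, and its derived group $G$ is simply connected and almost $\Q$-simple. We assume that the symmetric space $X$ of $G(\R)$ has complex dimension $d\geq1$. Then $G$ satisfies strong approximation.

\begin{remark}
Every group as in \eqref{TYPES} arises in this way. By the classification of classical groups, it is the special unitary group of a simple algebra with involution $(E,\dagger)$. In the first case we may take $\dagger$ to be of the second kind over a CM field. For forms of $\SL_2$, this requires tensoring the quaternion algebra with a CM extension of its center. In the second case $\dagger$ is symplectic, and $E$ has totally real center and splits at all real places. In both cases $E$ has a positive involution $*$, and $x^\dagger=\beta x^*\beta^{-1}$ with $\beta^*=-\beta$. Take $V=E$, $D=E^{\mathrm{op}}$ and $\langle x,y\rangle=\tr_{E/\Q}(x^*\beta^{-1}y)$. A suitable $h$ exists by \cite[\S4]{Kot}.
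\end{remark}

Choose a $*$-stable order $\mathcal O\subseteq D$ and an $\mathcal O$-lattice $\Lambda\subseteq V$ on which $\langle\,,\rangle$ is integral. Put
\[ \Gamma(N)\coloneqq\{\gamma\in G(\Q):\gamma\Lambda=\Lambda\text{ and }\gamma\text{ acts trivially on }\Lambda/N\Lambda\}. \]
This group is neat, and in particular torsion-free, for $N\geq3$. Every congruence subgroup of $G(\Q)$ lies in $\Gamma(1)$ for a suitable choice of $\Lambda$. A subgroup $\Delta\subseteq\Gamma(1)$ has \textbf{level prime to $m$} if it contains $\Gamma(N)$ for some $N$ prime to $m$. All these groups are of type $\mathrm{FP}_\infty$, and the torsion-free ones have finite classifying spaces and cohomological dimension at most $2d$ \cite{BS}.

An \textbf{arithmetic module} for a congruence subgroup $\Gamma\subseteq\Gamma(1)$ is a $\Gamma$-lattice $M$ such that the action on $M\otimes\Q$ extends to an algebraic representation of $G$. By $p$-adic continuity, for each prime $p$ there is an $e$ such that $\Gamma\cap\Gamma(p^e)$ acts trivially on $M/pM$.

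\begin{dfn}\label{SPLIT}
An odd prime $\ell$ is \textbf{split} if it splits completely in $F$, the lattice $\Lambda\otimes\Z_\ell$ is self-dual, and $\mathcal O\otimes\Z_\ell$ is a product of matrix algebras over $\Z_\ell$.
\end{dfn}

All but finitely many primes that split completely in $F$ are split. For a split prime $\ell$, let $\Sigma$ be a set of places of $F$ containing exactly one member of each $*$-orbit of places above $\ell$. For $v\in\Sigma$, choose a rank one idempotent $e_v$ in the corresponding matrix factor of $\mathcal O\otimes\Z_\ell$, with $e_v^*=e_v$ in type C. The modules $e_v(\Lambda\otimes\Z_\ell)$ are free of a common rank $n$. They identify the natural model of $G$ over $\Z_\ell$ with
\begin{equation}\label{GSPLIT}
\prod_{v\in\Sigma}\SL_n\quad\text{in type A},\qquad\qquad\prod_{v\in\Sigma}\Sp_n\quad\text{in type C}.
\end{equation}
In type C we use an antidiagonal alternating form. Let $B$ be the upper triangular Borel subgroup, and let $T$ be the diagonal torus, with coordinates $t_{v,i}$. The Weyl group $W$ consists of the tuples $(\sigma_v)_{v\in\Sigma}$ of permutations of $\{1,\dots,n\}$, where in type C each $\sigma_v$ must commute with $i\mapsto i'\coloneqq n+1-i$. The root datum of \eqref{GSPLIT} does not depend on $\ell$. We write $\rho=\dim T$.

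\subsection{Principal series and cuspidal modules}

Let $\ell$ be split, and let $k$ be a field of characteristic different from $\ell$. Modules over $k$ are finite-dimensional throughout. We regard $G(\F_\ell)$-modules as $\Gamma(1)$-modules by reduction modulo $\ell$.

\begin{dfn}
A character $\chi\colon T(\F_\ell)\to k^\times$ is \textbf{regular} if its stabilizer in $W$ is trivial. We put $I(\chi)\coloneqq\Ind_{B(\F_\ell)}^{G(\F_\ell)}\chi$. A $k[G(\F_\ell)]$-module $C$ is \textbf{cuspidal} if $C^{U(\F_\ell)}=0$ for the unipotent radical $U$ of every proper parabolic subgroup of $G_{\F_\ell}$.
\end{dfn}

The dual of $I(\chi)$ is $I(\chi^{-1})$, and the dual of a cuspidal module is cuspidal. In characteristic zero, Mackey's formula shows that $I(\chi)$ is absolutely irreducible for regular $\chi$, and that it determines the $W$-orbit of $\chi$. The following substitute in positive characteristic is known from the block theory of finite reductive groups. We include the short proof.

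\begin{lemma}\label{BLOCK}
Let $k$ be a finite field of characteristic $p\neq\ell$ that is sufficiently large for $G(\F_\ell)$. If $\chi$ is regular, then all composition factors of $I(\chi)$ are isomorphic.
\end{lemma}

\begin{proof}
In this proof, $G$, $B$ and $T$ stand for the groups of $\F_\ell$-points. Let $\mathfrak o$ be a complete discrete valuation ring of characteristic zero with residue field $k$ that contains the $|G|$-th roots of unity. The lifts $\theta\colon T\to\mathfrak o^\times$ of $\chi$ are regular and pairwise non-conjugate under $W$. So the $I(\theta)$ are distinct irreducible representations, each of dimension $[G:B]$. The sum of their central idempotents is
\[ \epsilon=\frac1{|B|}\sum_{g\in G}\Big(\Ind_B^G\sum_\theta\theta\Big)(g^{-1})\,g. \]
The values of $\sum_\theta\theta$ are divisible by the $p$-part of $|T|$, which is also the $p$-part of $|B|$. Hence $\epsilon\in\mathfrak o[G]$.

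Let $S$ be a composition factor of $I(\chi)$. Then $\epsilon$ acts as the identity on $S$, and hence on the lift to $\mathfrak o$ of the projective cover of $S$. The character of this lift is therefore a sum of characters of the $I(\theta)$. So the class of the projective cover in the Grothendieck group of $k[G]$ is a multiple of $[I(\chi)]$. The classes of distinct indecomposable projective modules are linearly independent \cite[\S16.1]{Se}. Thus $S$ is unique.
\end{proof}

\subsection{Two sublattices of the regular representation}

\begin{proposition}\label{LATTICES}
There are a constant $c\in(0,1)$ and a set $\cP$ of split primes, of positive natural density among all primes, with the following property. For each $\ell\in\cP$, the group ring $\Z[G(\F_\ell)]$ contains saturated left ideals $R^{\mathrm{ps}}_\ell$ and $R^{\mathrm{cu}}_\ell$, both of rank at least $c\,|G(\F_\ell)|$, such that for every sufficiently large finite field $k$ of characteristic $p\neq\ell$:
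\begin{enumerate}
\item each composition factor of $R^{\mathrm{ps}}_\ell\otimes k$ is a composition factor of $I(\chi)$ for some regular $\chi$;
\item $R^{\mathrm{cu}}_\ell\otimes k$ is cuspidal.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix distinct primes $p_1,p_2>|W|$ such that $W$ acts faithfully on $X^*(T)\otimes\F_{p_j}$ for $j=1,2$. A vector space over $\F_{p_j}$ is not a union of $|W|$ proper subspaces, so each of these two spaces contains a vector with trivial stabilizer. Let $\cP$ consist of all sufficiently large split primes $\ell\equiv1\pmod{p_1p_2}$. It has positive density by Chebotarev's theorem.

(1) Let $\Theta$ be the set of complex characters of $T(\F_\ell)$ whose restrictions to the $p_1$-torsion and to the $p_2$-torsion both have trivial stabilizer in $W$. Then $|\Theta|\geq(p_1p_2)^{-\rho}|T(\F_\ell)|$, and $\Theta$ is stable under $W$ and under Galois conjugation. The sum of the $I(\theta)$-isotypic components of $\CC[G(\F_\ell)]$, for $\theta\in\Theta$, is therefore defined over $\Q$. Let $R_\ell^{\mathrm{ps}}$ be its intersection with $\Z[G(\F_\ell)]$. By the Bruhat decomposition, $[G(\F_\ell):B(\F_\ell)]\geq[B(\F_\ell):T(\F_\ell)]$. Hence
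\[ \rk R_\ell^{\mathrm{ps}}=\frac{|\Theta|}{|W|}\,[G(\F_\ell):B(\F_\ell)]^2\geq\frac{|G(\F_\ell)|}{|W|(p_1p_2)^\rho}. \]
At least one of $p_1,p_2$ differs from $p$, so the reduction in characteristic $p$ of every $\theta\in\Theta$ is regular. Comparing Brauer characters gives (1).

(2) Let $R^{\mathrm{cu}}_\ell$ consist of the elements annihilated by left multiplication with $\sum_{u\in U(\F_\ell)}u$ for all unipotent radicals $U$ of proper parabolic subgroups. This is a saturated left ideal, and (2) holds because $|U(\F_\ell)|$ is invertible in $k$. Its rank is the sum of $(\dim\pi)^2$ over the irreducible cuspidal complex representations $\pi$.

Let $T'\subseteq G_{\F_\ell}$ be a Coxeter torus. It lies in no proper parabolic subgroup defined over $\F_\ell$. By Deligne and Lusztig \cite[Theorems 6.8, 7.1, 8.3]{DL}, each character of $T'(\F_\ell)$ in general position gives an irreducible cuspidal representation, whose dimension is the prime-to-$\ell$ part of $[G(\F_\ell):T'(\F_\ell)]$. At most $|W|$ characters give the same representation. As $\ell\to\infty$, there are $(1+o(1))\ell^\rho$ characters, of which $O(\ell^{\rho-1})$ are not in general position. The square of the dimension is $(1+o(1))\ell^{-\rho}|G(\F_\ell)|$. Hence $\rk R_\ell^{\mathrm{cu}}\geq|G(\F_\ell)|/(2|W|)$ for large $\ell$.
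\end{proof}

\section{Statement of the main results}\label{MAIN}

We keep the notation of Section \ref{GROUPS}, including the set $\cP$ of Proposition \ref{LATTICES}.

\begin{theorem}\label{VANISH}
Let $\ell\neq q$ be split primes, let $N\geq3$ be prime to $\ell q$, and let $\Delta$ be a torsion-free group with $\Gamma(N)\subseteq\Delta\subseteq\Gamma(1)$. Let $k$ be a finite field of characteristic $p\notin\{\ell,q\}$. Suppose that
\begin{enumerate}[label=\emph{(\alph*)}]
\item $\chi\colon T(\F_\ell)\to k^\times$ is a regular character,
\item $C$ is a cuspidal $k[G(\F_q)]$-module,
\item $Y$ is a $k[\Delta/\Gamma(N)]$-module.
\end{enumerate}
Then $H^i(\Delta;I(\chi)\otimes C\otimes Y)=0$ for all $i\neq d$. If $G$ is anisotropic over $\Q$, then $C$ need not be cuspidal.
\end{theorem}

The proof occupies Sections \ref{LOCAL}--\ref{PROOF}. Note that $p$ may divide $N$.

\begin{theorem}\label{GROWTH}
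There is a constant $\kappa<1$, depending only on $G$, with the following property. For every congruence subgroup $\Gamma\subseteq\Gamma(1)$ and every arithmetic $\Gamma$-module $M$, there is a constant $c_1$ such that the following holds. Let $\ell_1,\dots,\ell_r\in\cP$ be distinct, with $r\geq1$, let $\Gamma''\subseteq\Gamma$ be a subgroup of level prime to $\ell_1\cdots\ell_r$, and put $\Gamma'=\Gamma''\cap\Gamma(\ell_1\cdots\ell_r)$. Then, for all $i$ and all fields $K$,
\begin{align}
\frac{\log|\tors H_i(\Gamma';M)|}{[\Gamma:\Gamma']}&\leq c_1\kappa^r,\label{B1}\\
\left|\frac{\dim_KH_i(\Gamma';M\otimes K)}{[\Gamma:\Gamma']}-\rk(M)\,b_i^{(2)}(\Gamma)\right|&\leq c_1\kappa^r.\label{B2}
\end{align}
\end{theorem}

\begin{corollary}\label{MAINCOR}
Let $r(N)$ be the number of primes of $\cP$ that divide $N$ exactly once. The limits \eqref{LIM1} and \eqref{LIM2} hold along every sequence of levels with $r(N)\to\infty$. There is a set $\mathcal N$ of density one, containing all factorials, along which $r(N)\to\infty$.
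\end{corollary}

\begin{proof}
Fix $N_0$ with $\Gamma(N_0)\subseteq\Gamma$. Apply Theorem \ref{GROWTH} to those primes $\ell_1,\dots,\ell_r$ counted by $r(N)$ that do not divide $N_0$, with $\Gamma''=\Gamma\cap\Gamma(N/\ell_1\cdots\ell_r)$. This proves the first statement.

The conditions that $\ell$ divide $N$ exactly once are independent for distinct $\ell$, and have density $(\ell-1)/\ell^2$. The sum of these densities over $\cP$ diverges. So $\{N:r(N)\leq r\}$ has density zero for each $r$, and a diagonal argument gives a set of density one along which $r(N)\to\infty$. Finally, each prime in $(m/2,m]$ divides $m!$ exactly once. Hence $r(m!)\gg m/\log m$, and we may add the factorials to this set.
\end{proof}

\begin{example}
Let $\Gamma=\Sp_{2g}(\Z)$, so that $d=g(g+1)/2$. The groups $\Gamma(m!)$ form a decreasing chain of normal subgroups that is cofinal among congruence subgroups. There is $\alpha>0$ such that, in every degree $i$,
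\[ \log|\tors H_i(\Gamma(m!);\Z)|=O\big(e^{-\alpha m/\log m}\,[\Gamma:\Gamma(m!)]\big). \]
The same bound holds for $\dim H_i(\Gamma(m!);\F_p)$ when $i\neq d$, with a constant independent of $p$.
\end{example}

\begin{proof}[Proof of Theorem \ref{GROWTH}]
The dual of an arithmetic module is arithmetic. By the universal coefficient theorem, it therefore suffices to prove both bounds for cohomology. Only degrees $i\leq2d$ occur.

\medskip\noindent\textbf{Step 1: A filtration of the regular representation.}
Put $s=\lfloor(r-1)/2\rfloor$. Arrange $2s$ of the given primes in pairs, renamed $(\ell_1,q_1),\dots,(\ell_s,q_s)$. Let $\Delta$ be the intersection of $\Gamma''$ with the principal congruence subgroups for the remaining one or two primes. Then $\Delta$ is torsion-free, and its level is prime to every $\ell_jq_j$. By strong approximation,
\[ \Delta/\Gamma'\cong\prod_{j=1}^sG(\F_{\ell_j})\times G(\F_{q_j}). \]
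Shapiro's lemma gives $H^*(\Gamma';M)=H^*(\Delta;M\otimes R)$, and likewise over $K$, where
\[ R=R_1\otimes\dots\otimes R_s,\qquad R_j=\Z[G(\F_{\ell_j})]\otimes\Z[G(\F_{q_j})]. \]
The sublattice $A_j\coloneqq R^{\mathrm{ps}}_{\ell_j}\otimes R^{\mathrm{cu}}_{q_j}$ of $R_j$ is saturated, and $\rk A_j\geq c^2\rk R_j$. The tensor product of the filtrations $A_j\subseteq R_j$ is a filtration of $R$ with graded pieces
\[ R_J=\bigotimes_{j\in J}A_j\otimes\bigotimes_{j\notin J}R_j/A_j,\qquad J\subseteq\{1,\dots,s\}. \]
Let $A\subseteq R$ be the step of this filtration whose graded pieces are the $R_J$ with $|J|\geq2$. Then $Q\coloneqq R/A$ is a lattice, with graded pieces the $R_J$ with $|J|\leq1$. Hence
\begin{equation}\label{SMALL}
\rk Q\leq(s+1)(1-c^2)^{s-1}\,[\Delta:\Gamma'].
\end{equation}

\medskip\noindent\textbf{Step 2: The large part.}
We claim that, for every prime $p$,
\begin{equation}\label{ACYC}
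H^i(\Delta;M\otimes A\otimes\F_p)=0\qquad\text{for }i\neq d.
\end{equation}
We may replace $\F_p$ by a large finite extension $k$, and $A$ by $R_J$ with $|J|\geq2$. Choose $j\in J$ with $p\notin\{\ell_j,q_j\}$. Then
\[ M\otimes R_J\otimes k=(R^{\mathrm{ps}}_{\ell_j}\otimes k)\otimes C\otimes Y, \]
where $C=R^{\mathrm{cu}}_{q_j}\otimes k$ is cuspidal, and $Y$ is the tensor product of $M\otimes k$ with the factors of index different from $j$. Since $p\notin\{\ell_j,q_j\}$, the module $Y$ is trivial on some $\Gamma(N)\subseteq\Delta$ with $N\ge3$ prime to $\ell_jq_j$.

Write $h^i(-)=H^i(\Delta;-\otimes C\otimes Y)$. By Proposition \ref{LATTICES}, it suffices to show that $h^i(S)=0$ for $i\neq d$ whenever $S$ is a composition factor of $I(\chi)$ with $\chi$ regular. By Lemma \ref{BLOCK}, $I(\chi)$ is an iterated extension of copies of $S$. So $h^i(S)$ embeds into $h^i(I(\chi))$ in the lowest degree in which $h^*(S)$ is non-zero, and is a quotient of $h^i(I(\chi))$ in the highest such degree. By Theorem \ref{VANISH}, both degrees equal $d$. This proves \eqref{ACYC}.

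The groups $H^i(\Delta;M\otimes A)$ are finitely generated. Since \eqref{ACYC} holds for every $p$, they vanish for $i\neq d$ and are torsion-free for $i=d$. Hence \eqref{ACYC} also holds with any field $K$ in place of $\F_p$.

\medskip\noindent\textbf{Step 3: The small part.}
By Step 2, Lemma \ref{SUBADD} and the long exact sequence,
\begin{align*}
|\tors H^i(\Gamma';M)|&\leq|\tors H^i(\Delta;M\otimes Q)|&&\text{for all }i,\\
\dim_KH^i(\Gamma';M\otimes K)&\leq\dim_KH^i(\Delta;M\otimes Q\otimes K)&&\text{for }i\neq d.
\end{align*}
Now $H^i(\Delta;M\otimes Q)=H^i(\Gamma;M\otimes\Ind_\Delta^\Gamma Q)$, and likewise over $K$. The $\Gamma$-lattice $\Ind_\Delta^\Gamma Q$ has finite image. By \eqref{SMALL}, its rank is $O(\kappa^r[\Gamma:\Gamma'])$ for $\kappa=(1-c^2)^{1/3}$. Proposition \ref{RANKBOUND} gives \eqref{B1}, and also \eqref{B2} for $i\neq d$, where $b^{(2)}_i(\Gamma)=0$.

Finally, the alternating sum of the numbers $\dim_KH^i(\Gamma';M\otimes K)$ is $\rk M$ times the Euler characteristic of $\Gamma'$. The latter equals $(-1)^d[\Gamma:\Gamma']\,b_d^{(2)}(\Gamma)$. This gives \eqref{B2} for $i=d$.
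\end{proof}

\section{Kummer sheaves on local models}\label{LOCAL}

From now on, $\ell$ is a split prime and $k$ is a finite field of characteristic $p\neq\ell$. Sheaves are constructible \'etale sheaves of $k$-vector spaces. For a scheme $Z$ of finite type over $\Z_\ell$, we write $Z_\eta$ for its generic fiber, and $Z_{\bar\eta}$ and $Z_{\bar s}$ for its geometric fibers.

\subsection{Nearby cycles}

The nearby cycle functor $R\Psi$ sends complexes on $Z_\eta$ to complexes on $Z_{\bar s}$. We use the following standard properties, see \cite[\S4]{Il}.
\begin{enumerate}[label=$(N_\arabic*)$]
\item $R\Psi$ commutes with smooth pullback, with proper pushforward, and with tensoring by a lisse sheaf on $Z$. It is unchanged when $\Q_\ell$ is replaced by a finite extension.
\item $R\Psi$ sends perverse sheaves to perverse sheaves.
\end{enumerate}

Let $T_0$ be a split torus over $\Z_\ell$. The $(\ell-1)$-th power map is a finite \'etale Galois cover of $T_0$, whose group we identify with $T_0(\F_\ell)$ by Teichm\"uller lifts. A character $\psi\colon T_0(\F_\ell)\to k^\times$ thus defines a lisse sheaf $\cK_\psi$ of rank one on $T_0$, the \textbf{Kummer sheaf}. This construction is multiplicative in $\psi$ and compatible with homomorphisms of tori. The cover is connected over $\overline\F_\ell$, so $\cK_\psi$ is non-constant on $T_{0,\bar s}$ if $\psi\neq1$.

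Suppose we are given finitely many characters $\chi_\alpha\colon\F_\ell^\times\to k^\times$, and sections $\delta_\alpha$ of line bundles on $Z$ that vanish nowhere on $Z_\eta$. Near a point $z\in Z(\overline\F_\ell)$, trivializations of the bundles turn the $\delta_\alpha$ into functions $f_\alpha$. We define
\begin{equation}\label{PSIZ}
\Psi_z\coloneqq\Big(R\Psi\bigotimes_\alpha f_\alpha^*\cK_{\chi_\alpha}\Big)_z .
\end{equation}
Two generators of a principal ideal in a local ring differ by a unit, and a unit is \'etale locally an $(\ell-1)$-th power. So, up to isomorphism, $\Psi_z$ depends only on the ideals generated by the $f_\alpha$. By $(N_1)$, it is invariant under smooth pullback.

\subsection{The local model}

For $0\leq i\leq n$, let $E_i=\Z_\ell^n$ with basis $\varepsilon_1,\dots,\varepsilon_n$. Let $\varphi_i\colon E_i\to E_{i-1}$ multiply $\varepsilon_i$ by $\ell$ and fix the other basis vectors. We identify $E_n$ with $E_0$. In type C, the antidiagonal alternating form pairs $E_i$ perfectly with $E_{n-i}$, and $\varphi_i$ is adjoint to $\varphi_{i'}$.

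Fix integers $0\leq a_v\leq n$ for $v\in\Sigma$, with $a_v=n/2$ in type C.

\begin{dfn}
The \textbf{local model} $\cM$ is the projective $\Z_\ell$-scheme that classifies families of subbundles $\cF_{v,i}$ of $E_i$ of rank $a_v$, for $v\in\Sigma$ and $0\le i\le n$, such that
\[ \varphi_i(\cF_{v,i})\subseteq\cF_{v,i-1},\qquad\cF_{v,n}=\cF_{v,0},\qquad\text{and, in type C,}\quad\cF_{v,n-i}=\cF_{v,i}^\perp. \]
For $1\leq i\leq n$, let $\delta_{v,i}$ be the determinant of $\varphi_i\colon\cF_{v,i}\to\cF_{v,i-1}$. A point of $\cM(\overline\F_\ell)$ is \textbf{ordinary} if, for each $v$, exactly $a_v$ of the sections $\delta_{v,1},\dots,\delta_{v,n}$ vanish there.
\end{dfn}

Let $\mathcal I$ be the product over $\Sigma$ of the automorphism group schemes of the periodic chain $(E_i,\varphi_i)$, with its pairings in type C. It is smooth over $\Z_\ell$ \cite[Theorems 3.11, 3.16]{RZ}, it contains $T$, and it acts on $\cM$ preserving the ideal of each $\delta_{v,i}$. The special fiber of $\cM$ is a union of Iwahori orbits in an affine flag variety \cite{Go1,Go2}. By the affine Bruhat decomposition, every $\mathcal I(\overline\F_\ell)$-orbit in $\cM(\overline\F_\ell)$ contains a \textbf{coordinate point}. This is a point at which each $\cF_{v,i}$ is spanned by the $\varepsilon_j$ with $j$ in some set $J_{v,i}$.

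Let $\chi$ be a regular character of $T(\F_\ell)$. Since $T$ is a direct factor of the torus with coordinates $t_{v,i}$, we can write
\begin{equation}\label{CHI}
\chi(t)=\prod_{v,i}\chi_{v,i}(t_{v,i})
\end{equation}
with characters $\chi_{v,i}\colon\F_\ell^\times\to k^\times$. We form the complexes \eqref{PSIZ} on $\cM$ from the $\chi_{v,i}$ and the $\delta_{v,i}$.

\begin{proposition}\label{CLEAN}
If $z\in\cM(\overline\F_\ell)$ is not ordinary, then $\Psi_z=0$.
\end{proposition}

\begin{proof}
Since $\mathcal I$ is smooth, its $\overline\F_\ell$-points lift to the strict henselization of $\Z_\ell$. Hence $\Psi_z$, like the property of being ordinary, depends only on the orbit of $z$. We may therefore assume that $z$ is a coordinate point.

The inclusion $\varphi_i(\cF_{v,i})\subseteq\cF_{v,i-1}$ says that $J_{v,i}\setminus\{i\}\subseteq J_{v,i-1}$. If $J_{v,i-1}=J_{v,i}$, put $\sigma_v(i)=i$. Otherwise $J_{v,i-1}$ arises from $J_{v,i}$ by removing $i$ and adding one new element, which we call $\sigma_v(i)$. In both cases, the indicator functions satisfy
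\begin{equation}\label{STEP}
\mathbf 1_{J_{v,i-1}}-\mathbf 1_{J_{v,i}}=\mathbf 1_{\{\sigma_v(i)\}}-\mathbf 1_{\{i\}}.
\end{equation}
Summing over $i$ and using $J_{v,n}=J_{v,0}$, we see that $\sigma_v$ is a permutation. In type C, the set $J_{v,n-i}$ is the complement of $\{j':j\in J_{v,i}\}$. Together with \eqref{STEP}, this gives $\sigma_v(i')=\sigma_v(i)'$. So $\sigma=(\sigma_v)$ lies in $W$ in both types.

If $\sigma=1$, then $J_{v,i}$ is independent of $i$, and $\delta_{v,i}$ vanishes at $z$ exactly when $i$ belongs to this set. In that case $z$ is ordinary. Hence $\sigma\neq1$.

Let $Z\subseteq\cM$ be the open set on which each $\cF_{v,i}$ projects isomorphically onto the span of the $\varepsilon_j$ with $j\in J_{v,i}$. It is $T$-stable and contains the $T$-fixed point $z$. Over $Z$, the bundle $\cF_{v,i}$ has a basis $(b_j)_{j\in J_{v,i}}$ lifting these vectors. Let $f_{v,i}$ be the determinant of $\varphi_i$ in these bases. For $t\in T$, the corresponding basis of $t\cF_{v,i}$ is $(t_{v,j}^{-1}\,tb_j)_j$. Since $t$ commutes with $\varphi_i$, equation \eqref{STEP} gives
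\[ f_{v,i}(t\cdot x)=\frac{t_{v,\sigma_v(i)}}{t_{v,i}}\,f_{v,i}(x). \]
Let $\cK=\bigotimes f_{v,i}^*\cK_{\chi_{v,i}}$ on $Z_\eta$, and let $\mu\colon T\times Z\to Z$ be the action. It follows that
\[ \mu^*\cK\cong\cK_\psi\boxtimes\cK,\qquad\text{where}\quad\psi(t)=\chi(t)^{-1}\prod_{v,i}\chi_{v,i}(t_{v,\sigma_v(i)}). \]
Since $\chi$ is regular and $\sigma\neq1$, we have $\psi\neq1$.

Both $\mu$ and the projection $T\times Z\to Z$ are smooth, and $\cK_\psi$ is lisse on $T$. By $(N_1)$,
\[ \mu^*R\Psi\cK\cong\cK_\psi\boxtimes R\Psi\cK. \]
Restrict this isomorphism to $T_{\bar s}\times\{z\}$, which $\mu$ maps to $z$. For every $m$, we find that the constant sheaf with value $H^m(\Psi_z)$ on $T_{\bar s}$ is isomorphic to $\cK_\psi\otimes H^m(\Psi_z)$. As $\cK_\psi$ is non-constant, $H^m(\Psi_z)=0$.
\end{proof}

\begin{example}
For $G=\SL_2$, the local model has one non-ordinary point. Near it, $\cM$ is given by $f_1f_2=\ell$. The Milnor fiber is an annulus, on which the Kummer sheaf has monodromy $\chi_1/\chi_2$. Proposition \ref{CLEAN} then says that a circle has no cohomology with coefficients in a non-trivial local system of rank one.
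\end{example}

\section{Integral models and their compactifications}\label{MODELS}

The results in this section are taken from the literature, and we state them in the form in which they will be used.

\subsection{Good reduction}

Let $N\geq3$ be prime to $\ell$, and let $\widetilde K(N)\subseteq\widetilde G(\mathbb A_f)$ be the principal congruence subgroup of level $N$ defined by $\Lambda$. Fix an isomorphism $\overline\Q_\ell\cong\CC$. Since $\ell$ splits completely in $F$, it embeds the reflex field into $\Q_\ell$.

By \cite[\S5]{Kot}, there is a smooth quasi-projective $\Z_\ell$-scheme $\cS$ classifying abelian schemes $\mathcal A$ with prime-to-$\ell$ polarization, $\mathcal O$-action and level $\widetilde K(N)$ structure of the type prescribed by the datum. One connected component of $\cS(\CC)$ is the quotient of $X$ by its stabilizer in $\widetilde G(\Q)\cap\widetilde K(N)$ \cite[\S8]{Kot}. The torus $\widetilde G/G$ is isogenous to the product of $\mathbb G_m$ and a torus that is compact over $\R$, so its arithmetic subgroups are finite. By neatness, $\widetilde G(\Q)\cap\widetilde K(N)=\Gamma(N)$. The component is thus
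\[ S^\circ\coloneqq\Gamma(N)\backslash X. \]

\begin{theorem}[Faltings--Chai {\cite[Chapter V]{FC}}, Lan {\cite[Theorems 6.4.1.1, 7.2.4.1]{La1}, \cite{La2}}]\label{MINCOMP}
There is an open immersion $j\colon\cS\to\cS^*$ into a flat projective $\Z_\ell$-scheme, such that $\cS^*(\CC)$ is the Baily--Borel compactification of $\cS(\CC)$. The Hodge line bundle $\omega$ extends to an ample line bundle on $\cS^*$. A toroidal compactification of $\cS$ maps onto $\cS^*$ with geometrically connected fibers. It carries a semi-abelian extension of $\mathcal A$, whose Hodge line bundle is the pullback of $\omega$.
\end{theorem}

The Hasse invariant is a section of $\omega^{\ell-1}$ on the special fiber of the toroidal compactification. Since the fibers are geometrically connected, some $\ell$-power of it descends to $\cS^*_{\bar s}$. The non-vanishing locus of a section of an ample line bundle on a projective scheme is affine. This gives the following well-known consequence.

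\begin{corollary}\label{AFFINE}
The ordinary locus of $\cS_{\bar s}$ is contained in an affine open subset of $\cS^*_{\bar s}$.
\end{corollary}

Let $q\nmid N\ell$ be another split prime. The moduli space of level $\widetilde K(N\ell q)$ in characteristic zero is a finite \'etale Galois cover of $\cS_\eta$ with group
\[ \Phi\coloneqq\widetilde G(\F_\ell)\times\widetilde G(\F_q). \]
So every $k[\Phi]$-module defines a lisse sheaf on $\cS_\eta$. Let $\cS'$ be the normalization of $\cS$ in this cover. By \cite{La3}, see also \cite[\S2]{LS2}, it has a toroidal compactification $J\colon\cS'\to\cS'^{\,\mathrm{tor}}$ with a proper morphism to $\cS^*$, under which the preimage of $\cS$ is $\cS'$.

\begin{theorem}[Lan--Stroh {\cite{LS1}, \cite[\S4]{LS2}}]\label{LANSTROH}
For the constant sheaf $k$, the natural map $J_!R\Psi k\to R\Psi J_!k$ is an isomorphism. In other words, $R\Psi J_!k$ vanishes on the boundary of $\cS'^{\,\mathrm{tor}}_{\bar s}$.
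\end{theorem}

\subsection{Iwahori level}

For $v\in\Sigma$, the $\ell$-divisible group $H_v\coloneqq e_v\mathcal A[\ell^\infty]$ over $\cS$ has height $n$ and constant dimension $a_v$. In type C it is principally polarized, and $a_v=n/2$. The group $\mathcal A[\ell^\infty]$ is a product of copies of the $H_v$ and of their duals.

Let $\pi\colon\cS_\Iw\to\cS$ be the scheme that classifies, for each $v\in\Sigma$, a flag
\[ 0=K_{v,0}\subset K_{v,1}\subset\dots\subset K_{v,n}=H_v[\ell] \]
of finite locally free subgroup schemes, with $K_{v,i}$ of order $\ell^i$ and, in type C, $K_{v,n-i}=K_{v,i}^\perp$. The map $\pi$ is proper. On generic fibers it is the finite \'etale cover associated with the $\Phi$-set of flags, that is, with $G(\F_\ell)/B(\F_\ell)$.

Put $\mathcal G_{v,i}=K_{v,i}/K_{v,i-1}$. Let $\mathcal A_{v,i}$ be the quotient of $\mathcal A$ by the $\mathcal O$-stable subgroup generated by $K_{v,i}$. Let $\omega_{v,i}$ be the $e_v$-part of its sheaf of invariant differentials, a vector bundle of rank $a_v$. The isogeny $\mathcal A_{v,i-1}\to\mathcal A_{v,i}$ gives an exact sequence
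\begin{equation}\label{OMEGA}
\omega_{v,i}\longrightarrow\omega_{v,i-1}\longrightarrow\omega_{\mathcal G_{v,i}}\longrightarrow0.
\end{equation}

\begin{theorem}[Rapoport--Zink {\cite[Chapters 3, 6]{RZ}}, see also {\cite[\S6]{Ha}}]\label{DIAGRAM}
There are smooth morphisms
\[ \cS_\Iw\longleftarrow\widetilde\cS_\Iw\longrightarrow\cM, \]
the first of which is surjective, such that the pullback of $\omega_{v,i}\to\omega_{v,i-1}$ is isomorphic to the pullback of $\varphi_i\colon\cF_{v,i}\to\cF_{v,i-1}$ for all $v$ and $i$.
\end{theorem}

Here $\widetilde\cS_\Iw$ parametrizes isomorphisms from the $e_v$-parts of the chains $H^1_{\mathrm{dR}}(\mathcal A_{v,\bullet})$ to the standard chain $E_\bullet$, and the second map records the Hodge filtrations. The cited sources use the dual, covariant, convention.

\begin{theorem}[Tate--Oort \cite{TO}]\label{OT}
A finite locally free group scheme $\mathcal G$ of order $\ell$ over a $\Z_\ell$-scheme is Zariski locally of the form $\operatorname{Spec}R[x]/(x^\ell-ax)$ with $a\in R$. The zero section is $x=0$, and $\F_\ell^\times$ acts on $x$ through the Teichm\"uller character.
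\end{theorem}

In particular, $\omega_{\mathcal G}\cong R/(a)$. Over $R[1/\ell]$, the element $a$ is invertible, and the $\F_\ell^\times$-torsor of generators of $\mathcal G$ is given by $x^{\ell-1}=a$.

\section{Proof of Theorem \ref{VANISH}}\label{PROOF}

Let $\ell,q,N,k,\chi$ and $C$ be as in the theorem. Formula \eqref{CHI} extends $\chi$ to the upper triangular subgroup of $\widetilde G(\F_\ell)$. Let $\widetilde I$ be the induced representation of $\widetilde G(\F_\ell)$. Its restriction to $G(\F_\ell)$ is $I(\chi)$. Let $\widetilde C$ be the representation of $\widetilde G(\F_q)$ induced from $C$. Its restriction to $G(\F_q)$ contains $C$ as a direct summand.

Let $\widetilde\cV$ be the sheaf on $\cS_\eta$ defined by the $k[\Phi]$-module $\widetilde I\otimes\widetilde C$. Let $\cV$ be the local system on $S^\circ$ defined by $I(\chi)\otimes C$, extended by zero to the other components of $\cS_{\bar\eta}$. After a finite extension of $\Q_\ell$, which is harmless by $(N_1)$, the sheaf $\cV$ is a direct summand of $\widetilde\cV$. We use the comparison between \'etale and singular cohomology without further comment.

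\begin{proposition}[The interior]\label{INTERIOR}
The complex $R\Psi\widetilde\cV$ vanishes at every non-ordinary point of $\cS(\overline\F_\ell)$.
\end{proposition}

\begin{proof}
On $\cS_{\Iw,\eta}$, push out the torsor of generators of $\mathcal G_{v,i}$ along $\chi_{v,i}$, and let $\mathcal L$ be the tensor product of the resulting rank one sheaves. Then $\pi_*\mathcal L$ is the sheaf defined by $\widetilde I$. (A different convention for torsors replaces $\chi$ by $\chi^{-1}$, which is also regular.) Since $q\neq\ell$, the sheaf defined by $\widetilde C$ extends to a lisse sheaf on $\cS$. By $(N_1)$ and proper base change, it suffices to show that $(R\Psi\mathcal L)_x=0$ for each $x\in\cS_\Iw(\overline\F_\ell)$ at which $\mathcal A$ is not ordinary.

By Theorem \ref{OT}, near $x$ we have $\mathcal L\cong\bigotimes a_{v,i}^*\cK_{\chi_{v,i}}$, where the function $a_{v,i}$ generates the Fitting ideal of $\omega_{\mathcal G_{v,i}}$. By \eqref{OMEGA}, this ideal is also generated by the determinant of $\omega_{v,i}\to\omega_{v,i-1}$. Lift $x$ to $\widetilde\cS_\Iw$, and let $z\in\cM(\overline\F_\ell)$ be the image of the lift. By Theorem \ref{DIAGRAM}, $(R\Psi\mathcal L)_x\cong\Psi_z$.

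Suppose that $z$ were ordinary. The group $\mathcal G_{v,i}$ is \'etale at $x$ exactly when $\delta_{v,i}(z)\neq0$. So the \'etale part of $H_v$ at $x$ would have height $n-a_v$. Its connected part would have height equal to its dimension $a_v$, and hence be multiplicative. Then each $H_v$, and therefore $\mathcal A$, would be ordinary at $x$. Thus $z$ is not ordinary, and $\Psi_z=0$ by Proposition \ref{CLEAN}.
\end{proof}

\begin{proposition}[The boundary in characteristic $\ell$]\label{BDRY1}
The complex $R\Psi j_!\widetilde\cV$ vanishes on $\cS^*_{\bar s}\setminus\cS_{\bar s}$.
\end{proposition}

\begin{proof}
Fix a geometric point $x$ of the boundary. For a $k[\Phi]$-module $L$, regarded as a sheaf on $\cS_\eta$, put $h^m(L)=H^m\big((R\Psi j_!L)_x\big)$. This is a cohomological functor in $L$ that vanishes for $m<0$.

The pushforward of $J_!k$ from $\cS'^{\,\mathrm{tor}}_\eta$ to $\cS^*_\eta$ is $j_!k[\Phi]$. So Theorem \ref{LANSTROH}, $(N_1)$ and proper base change show that $h^*$ vanishes on free modules. Every module $L$ embeds into a free module $L'$, and then $h^m(L)\cong h^{m-1}(L'/L)$. By induction on $m$, we get $h^m(L)=0$ for all $m$ and all $L$.
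\end{proof}

\begin{proposition}[The boundary in characteristic zero]\label{BDRY2}
On $\cS^*_{\bar\eta}$, the natural map $j_!\cV\to Rj_*\cV$ is an isomorphism. In particular, $j_!\cV[d]$ is perverse.
\end{proposition}

\begin{proof}
The second statement follows from the first, because $\cV[d]$ is perverse, $j_!$ is right $t$-exact and $Rj_*$ is left $t$-exact. If $G$ is anisotropic, then $S^\circ$ is compact, and the first statement is trivial for any $C$.

In general, let $y$ be a boundary point of the Baily--Borel compactification of $S^\circ$. It lifts to a point of a rational boundary component, whose normalizer is a proper parabolic $\Q$-subgroup of $G$. Let $U$ be the unipotent radical of this subgroup. The stalk of $Rj_*\cV$ at $y$ computes $H^*(\Gamma_y;I(\chi)\otimes C)$, where $\Gamma_y\subseteq\Gamma(N)$ is the stabilizer of the lifted point, see \cite{Pi}. The group $\Gamma_y$ has the normal subgroup $\Gamma_U\coloneqq\Gamma(N\ell)\cap U(\Q)$, which acts trivially on $I(\chi)$. By the Hochschild--Serre spectral sequence, it suffices to show that $H^*(\Gamma_U;C)=0$.

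The scheme of parabolic subgroups of $G_{\Z_q}$ is proper, so our parabolic subgroup extends over $\Z_q$. Hence $U$ extends to a smooth group scheme, whose special fiber is the unipotent radical of a proper parabolic subgroup of $G_{\F_q}$. By strong approximation for $U$, the group $\Gamma_U$ maps onto $U(\F_q)$. Since $C$ is cuspidal, $H^0(\Gamma_U;C)=0$. A finite module without invariants over a nilpotent group has no cohomology in any degree \cite{Ro}.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{VANISH}.}
Put $P\coloneqq R\Psi j_!\cV[d]$. By Proposition \ref{BDRY2} and $(N_2)$, this is a perverse sheaf on $\cS^*_{\bar s}$. It is a direct summand of $R\Psi j_!\widetilde\cV[d]$. By Propositions \ref{INTERIOR} and \ref{BDRY1}, its stalks vanish outside the ordinary locus of $\cS_{\bar s}$. By Corollary \ref{AFFINE}, $P$ is therefore the extension by zero of its restriction to an affine open set $\Omega\subseteq\cS^*_{\bar s}$. Since $\cS^*$ is proper,
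\[ H^i_c(S^\circ;\cV)=H^i(\cS^*_{\bar\eta};j_!\cV)=H^{i-d}(\cS^*_{\bar s};P)=H_c^{i-d}(\Omega;P). \]
By Artin's vanishing theorem \cite[\S4.1]{BBD}, a perverse sheaf on an affine scheme has no compactly supported cohomology in negative degrees. Together with Proposition \ref{BDRY2}, this gives
\begin{equation}\label{LOW}
H^i(S^\circ;\cV)=H^i_c(S^\circ;\cV)=0\qquad\text{for }i<d.
\end{equation}

Now let $\Delta$ and $Y$ be as in the theorem, and put $L=I(\chi)\otimes C\otimes Y$. The map $S^\circ\to\Delta\backslash X$ is a finite Galois cover, and the pullback of $L$ to $S^\circ$ is a sum of copies of $\cV$. The Hochschild--Serre spectral sequences of this cover, with and without compact supports, and \eqref{LOW} show that
\[ H^i(\Delta\backslash X;L)=H^i_c(\Delta\backslash X;L)=0\qquad\text{for }i<d. \]
The same holds for $L^\vee=I(\chi^{-1})\otimes C^\vee\otimes Y^\vee$, which satisfies the same hypotheses. For $i>d$, Poincar\'e duality on the oriented $2d$-manifold $\Delta\backslash X$ gives
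\[ H^i(\Delta\backslash X;L)\cong H_c^{2d-i}(\Delta\backslash X;L^\vee)^\vee=0. \]
Since $\Delta\backslash X$ is a classifying space for $\Delta$, the theorem follows. \qed

\begin{thebibliography}{99}\small

\bibitem{ABB} M. Ab\'ert, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov, J. Raimbault, I. Samet, \emph{On the growth of $L^2$-invariants for sequences of lattices in Lie groups}, Ann. of Math. 185 (2017).

\bibitem{ABFG} M. Ab\'ert, N. Bergeron, M. Fr\k{a}czyk, D. Gaboriau, \emph{On homology torsion growth}, J. Eur. Math. Soc. 27 (2025).

\bibitem{AGN} M. Ab\'ert, T. Gelander, N. Nikolov, \emph{Rank, combinatorial cost, and homology torsion growth in higher rank lattices}, Duke Math. J. 166 (2017).

\bibitem{AOS1} G. Avramidi, B. Okun, K. Schreve, \emph{Mod $p$ and torsion homology growth in nonpositive curvature}, Invent. Math. 226 (2021).

\bibitem{AOS2} G. Avramidi, B. Okun, K. Schreve, \emph{Edge subdivisions and the $L^2$-homology of right-angled Coxeter groups}, arXiv:2411.08009.

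\bibitem{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{BV} N. Bergeron, A. Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu 12 (2013).

\bibitem{BS} A. Borel, J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973).

\bibitem{Bo} P. Boyer, \emph{Sur la torsion dans la cohomologie des vari\'et\'es de Shimura de Kottwitz--Harris--Taylor}, J. Inst. Math. Jussieu 18 (2019).

\bibitem{CS} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).

\bibitem{DL} P. Deligne, G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).

\bibitem{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem{FMW} M. Fr\k{a}czyk, S. Mellick, A. Wilkens, \emph{Poisson--Voronoi tessellations and fixed price in higher rank}, arXiv:2307.01194.

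\bibitem{Go1} U. G\"ortz, \emph{On the flatness of models of certain Shimura varieties of PEL-type}, Math. Ann. 321 (2001).

\bibitem{Go2} U. G\"ortz, \emph{On the flatness of local models for the symplectic group}, Adv. Math. 176 (2003).

\bibitem{Gr} D. Grayson, \emph{Reduction theory using semistability}, Comment. Math. Helv. 59 (1984).

\bibitem{Ha} T. Haines, \emph{Introduction to Shimura varieties with bad reduction of parahoric type}, in: Harmonic analysis, the trace formula, and Shimura varieties, Clay Math. Proc. 4, 2005.

\bibitem{HR} T. Haines, M. Rapoport, \emph{Shimura varieties with $\Gamma_1(p)$-level via Hecke algebra isomorphisms: the Drinfeld case}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem{HL} L. Hamann, S. Y. Lee, \emph{Torsion vanishing for some Shimura varieties}, arXiv preprint, 2023.

\bibitem{Il} L. Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223 (1994).

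\bibitem{Kos} T. Koshikawa, \emph{On the generic part of the cohomology of local and global Shimura varieties}, arXiv preprint, 2021.

\bibitem{Kot} R. Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. 5 (1992).

\bibitem{La1} K.-W. Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties}, Princeton University Press, 2013.

\bibitem{La2} K.-W. Lan, \emph{Comparison between analytic and algebraic constructions of toroidal compactifications of PEL-type Shimura varieties}, J. Reine Angew. Math. 664 (2012).

\bibitem{La3} K.-W. Lan, \emph{Compactifications of PEL-type Shimura varieties in ramified characteristics}, Forum Math. Sigma 4 (2016).

\bibitem{LS1} K.-W. Lan, B. Stroh, \emph{Nearby cycles of automorphic \'etale sheaves}, Compos. Math. 154 (2018).

\bibitem{LS2} K.-W. Lan, B. Stroh, \emph{Nearby cycles of automorphic \'etale sheaves, II}, in: Cohomology of arithmetic groups, Springer Proc. Math. Stat. 245, 2018.

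\bibitem{LSuh} K.-W. Lan, J. Suh, \emph{Vanishing theorems for torsion automorphic sheaves on compact PEL-type Shimura varieties}, Duke Math. J. 161 (2012).

\bibitem{LLMSU} K. Li, C. L\"oh, M. Moraschini, R. Sauer, M. Uschold, \emph{The cheap embedding principle: Dynamical upper bounds for homology growth}, arXiv:2508.01347.

\bibitem{Lu94} W. L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994).

\bibitem{Ma} S. Marshall, \emph{Endoscopy and cohomology growth on $U(3)$}, Compos. Math. 150 (2014).

\bibitem{Ol} M. Olbrich, \emph{$L^2$-invariants of locally symmetric spaces}, Doc. Math. 7 (2002).

\bibitem{Pi} R. Pink, \emph{On $\ell$-adic sheaves on Shimura varieties and their higher direct images in the Baily--Borel compactification}, Math. Ann. 292 (1992).

\bibitem{RZ} M. Rapoport, Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, 1996.

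\bibitem{Ro} D. J. S. Robinson, \emph{The vanishing of certain homology and cohomology groups}, J. Pure Appl. Algebra 7 (1976).

\bibitem{Se} J.-P. Serre, \emph{Linear representations of finite groups}, Springer, 1977.

\bibitem{Sl} R. Slutsky, \emph{Sparse random covers and growth of torsion in first homology}, arXiv:2608.05037.

\bibitem{TO} J. Tate, F. Oort, \emph{Group schemes of prime order}, Ann. Sci. \'Ec. Norm. Sup\'er. 3 (1970).

\bibitem{Wa1} B. Wa\ss ermann, \emph{An $L^2$-Cheeger M\"uller theorem on compact manifolds-with-boundary}, arXiv preprint, April 2020.

\bibitem{Wa2} B. Wa\ss ermann, \emph{The $L^2$-torsion for representations of hyperbolic lattices}, arXiv:2012.00380.

\end{thebibliography}

\end{document}
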